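\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}

\title[The least number of singular fibers]{The least number of singular fibers of a Lefschetz fibration over the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

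\begin{document}

\begin{abstract}
We prove that the least number of singular fibers of a non-trivial Lefschetz fibration of genus $g$ over the sphere is $2g+4$ for even $g\ge 10$ and $2g+10$ for odd $g\ge 25$. The proof counts Seiberg-Witten monopoles of rank two. As an application, we show that the supremum of the slopes of Lefschetz fibrations over the sphere is $9$.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

Lefschetz fibrations translate symplectic four-manifolds into positive relations in mapping class groups, and Seiberg-Witten theory places strong restrictions on such relations. The first thing to ask about a relation is how short it can be. In this paper, a \emph{Lefschetz fibration} is a map from a closed, connected, oriented and smooth four-manifold $X$ to $S^2$, unless another base is specified, with connected fibers of genus $g\ge2$ and with $n\ge 1$ critical points. Each critical point is modeled on $(z_1,z_2)\mapsto z_1z_2$ in oriented charts. We assume that the critical points lie in distinct fibers and that no vanishing cycle bounds a disk in the fiber. Such fibrations correspond to factorizations of the identity of the genus $g$ mapping class group into $n$ right-handed Dehn twists along essential curves. Let $N(g)$ denote the least possible value of $n$. The following problem goes back to the late 1990s (see \cite{St1,KO}).

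\begin{problem}
Determine $N(g)$.
\end{problem}

Generalizing an example of Matsumoto \cite{Ma}, Cadavid \cite{C} and Korkmaz \cite{K} constructed fibrations which show that
\begin{equation}\label{examples}
N(g)\le 2g+4\quad(g\text{ even}),\qquad N(g)\le 2g+10\quad(g\text{ odd}).
\end{equation}
These are not always optimal, since $N(2)=7$ (see \cite{BK}). Lower bounds were obtained from Seiberg-Witten theory by Stipsicz \cite{St1} and Li \cite{Li}, and Stipsicz \cite{St2} studied in detail the total spaces with $b_2^+=1$. For general total spaces, however, the best lower bounds of which we are aware grow like $8g/5$, so that even the growth rate of $N(g)$ was undetermined. Our main theorem solves the problem for all but finitely many $g$.

\begin{theorem}\label{main}
We have
\[
N(g)=\begin{cases}2g+4&(g\text{ even and }g\ge10)\\ 2g+10&(g\text{ odd and }g\ge 25).\end{cases}
\]
\end{theorem}

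We also describe, in every genus, the fibrations with few singular fibers.

\begin{theorem}\label{structure}
If a Lefschetz fibration satisfies $n<(12g-4)/5$, then $X$ is a blow-up of an $S^2$-bundle over a surface of genus $h\le g/2$, a fiber has intersection number $2$ with a sphere of the ruling, and $n\ge 8g+4-12h$.
\end{theorem}

Our starting point is the virtual dimension $d(\mathfrak{s})=(c_1(\mathfrak{s})^2-2\chi-3\sigma)/4$ of the Seiberg-Witten moduli space of a $\mathrm{spin}^c$ structure $\mathfrak{s}$, where $\chi$ and $\sigma$ denote the Euler characteristic and the signature. Kato, Kishimoto, Nakamura and Yasui \cite{KKNY} bounded $d(\mathfrak{s})$ from above by means of the Bauer-Furuta invariant. We need an upper bound which still carries information when $d(\mathfrak{s})=0$. The negative spinor bundle $S^-$ of $\mathfrak{s}$ satisfies
\[
3c_2(S^-)-c_1(S^-)^2=\chi-3\sigma-d(\mathfrak{s}),
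\]
and there are rank two monopole equations which have no solution when the left hand side is negative. By counting their solutions, we will prove $d(\mathfrak{s})\le\chi-3\sigma$ for the canonical $\mathrm{spin}^c$ structure of a symplectic four-manifold without $1$-handles (Theorem \ref{no handles}). We then apply this to twisted fiber sums of an arbitrary Lefschetz fibration.

For the canonical $\mathrm{spin}^c$ structure, this bound is the Bogomolov-Miyaoka-Yau inequality. Feehan and Leness \cite{FL} have a program for proving that inequality by Morse theory on a moduli space of non-abelian monopoles. Our equations and argument differ from theirs. The equations are the $PU(2,1)$ form of those of Kapustin and Witten \cite{KW}, and the idea of using this group comes from Simpson's proof for complex surfaces \cite{Si}. The count adapts an argument of Taubes \cite{T1}, and the compactness comes from Witten's deformation by a Morse function \cite{W}. Gauge theoretic restrictions of another kind on four-manifolds without $1$-handles were found by Yasui \cite{Y}.

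\begin{corollary}
Suppose that a Lefschetz fibration has exactly $N(g)$ singular fibers, and let $\Sigma_h$ be the closed oriented surface of genus $h=\lfloor g/2\rfloor$. Then $X$ is diffeomorphic to $(\Sigma_h\times S^2)\#4\overline{\C P^2}$ for even $g\ge14$, and to $(\Sigma_h\times S^2)\#8\overline{\C P^2}$ for odd $g\ge29$.
\end{corollary}

\begin{proof}
In this range $N(g)<(12g-4)/5$, so Theorem \ref{structure} applies and forces the base of the ruling to have genus $\lfloor g/2\rfloor$. The number of blow-ups is determined by $\chi(X)=n-4g+4$.
\end{proof}

\begin{remark}
Gompf's conjecture, that a symplectic four-manifold with $\chi<0$ is a blow-up of a ruled surface, predicts $n\ge4g-4$ for all other total spaces. We do not reach this bound. Nor do we prove the Bogomolov-Miyaoka-Yau inequality in the presence of $1$-handles, or determine $N(g)$ in the genera omitted from Theorem \ref{main}.
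\end{remark}

The method has a second application. The \emph{slope} of a Lefschetz fibration is the ratio of $c_1(X)^2+8(g-1)$ to $(\chi+\sigma)/4+g-1$, which equals $12-4n/(n+\sigma)$. The known bound $\sigma\le n-4$ (see \cite{Li,O}) shows that it is less than $10$, and Baykur and Hamada \cite{BH} constructed fibrations with $\sigma>0$, that is, with slope greater than $8$.

\begin{theorem}\label{slope}
Every Lefschetz fibration satisfies $\sigma(X)<n/3$, and the constant $1/3$ is optimal. Equivalently, the supremum of the slopes is $9$, and it is not attained.
\end{theorem}

\section{Lower bound}\label{lower bound}

In this section we deduce Theorems \ref{main} and \ref{structure} from the following theorem, whose proof occupies Section \ref{computation}.

\begin{theorem}\label{no handles}
If a closed connected symplectic four-manifold has a handle decomposition without $1$-handles, then $3\sigma\le\chi$.
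\end{theorem}

Let $X\to S^2$ be a Lefschetz fibration with regular fiber $\Sigma$. We recall some standard facts from \cite[Chapters 8 and 10]{GS}. We have $\chi=n-4g+4$, the map $\pi_1(\Sigma)\to\pi_1(X)$ is onto, and $X$ has a symplectic form for which $\Sigma$ is symplectic. Let $K$ denote its canonical class. Since $X$ is almost complex,
\[
\lambda=\frac{n+\sigma}{4}=\frac{\chi+\sigma}{4}+g-1
\]
is an integer. By \cite{Sm}, at least one vanishing cycle is non-separating. A non-empty product of positive transvections in a single direction is not the identity, so the vanishing cycles span a subgroup of rank at least two in $H_1(\Sigma)$. Hence, as in \cite{Li},
\begin{equation}\label{betti}
b_1(X)\le 2g-2\quad\text{and}\quad b_2(X)=\chi-2+2b_1(X)\le n-2.
\end{equation}

\begin{proposition}\label{signature}
We have $3\sigma(X)<n$, or equivalently, $n\ge3\lambda+1$.
\end{proposition}

\begin{proof}
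Decompose $\Sigma$ into one $0$-handle, $2g$ $1$-handles and one $2$-handle. For $1\le j\le 2g$, let $c_j$ be a simple closed curve which runs once over the $j$-th $1$-handle and misses the others. Each $c_j$ is non-separating, so a conjugate of the monodromy factorization of $X$ contains the twist along $c_j$. The product of these $2g$ conjugates defines a fiber sum $Z$ of $2g$ copies of $X$. It is symplectic, and
\[
\chi(Z)=2gn-4g+4,\qquad\sigma(Z)=2g\,\sigma(X).
\]
The manifold $Z$ is obtained from $\Sigma\times D^2$ by attaching $2$-handles along the vanishing cycles, placed in distinct fibers over $\partial D^2$, and then a second copy of $\Sigma\times D^2$, which contributes handles of indices $2,3,4$. The curve $c_j$ meets the belt sphere of the $j$-th $1$-handle once and misses the other belt spheres. So all $1$-handles cancel. By Theorem \ref{no handles}, we get $2g(n-3\sigma(X))\ge4g-4>0$. Finally, $n-3\sigma=4(n-3\lambda)$.
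\end{proof}

By Taubes \cite{T2} and Liu \cite{Liu}, together with \cite{Mc}, a minimal symplectic four-manifold with $K^2<0$ is an $S^2$-bundle with symplectic fibers over a surface of genus at least two. So there are two cases to consider. The estimate for $\lambda$ in the first lemma below, and the second lemma, follow the methods of \cite{St1,Li,St2}.

\begin{lemma}\label{non-ruled}
If a minimal model of $X$ has $K^2\ge0$, then
\[
n\ge3\left\lceil\frac{4g-3}{5}\right\rceil+1\ge\frac{12g-4}{5}.
\]
\end{lemma}

\begin{proof}
The number of blow-ups is at most $b_2^-(X)$. Then by \eqref{betti},
\[
2n-8g+8+3\sigma=K^2\ge-b_2^-(X)\ge-\frac{n-2-\sigma}{2}.
\]
This says that $10\lambda\ge8g-7$, and so $5\lambda\ge4g-3$. Now apply Proposition \ref{signature}.
\end{proof}

\begin{lemma}\label{ruled}
Suppose that $X$ is a symplectic blow-up of an $S^2$-bundle over a surface of genus $h\ge2$. Let $R$ be the class of a sphere of the ruling, and set $\delta=\Sigma\cdot R$. Then either $\delta\ge3$ and $n\ge(8g-4)/3$, or $\delta=2$, $h\le g/2$ and $n\ge8g+4-12h$.
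\end{lemma}

\begin{proof}
Let $e_1,\dots,e_k$ be the exceptional classes. Comparing Euler characteristics gives $n=4(g-h)+k$. Take a rational class $U$ orthogonal to all $e_i$ with $U^2=0$ and $U\cdot R=1$. Then
\[
K=-2U+(2h-2)R+\sum e_i,\qquad[\Sigma]=\delta U+aR-\sum m_ie_i
\]
with $m_i\in\Z$. The classes $[\Sigma]$ and $R$ have square zero and positive area, and they are not proportional because $K\cdot\Sigma>0>K\cdot R$. Since $b_2^+=1$, we get $\delta>0$. The equations $\Sigma^2=0$ and $K\cdot\Sigma=2g-2$ give
\begin{equation}\label{genus}
2g-2=\delta(2h-2)+\frac1\delta\sum m_i(\delta-m_i).
\end{equation}
If $\delta=1$, then $g\le h$, which contradicts \eqref{betti}. So $\delta\ge2$.

The projection of $\Sigma$ to the base of the ruling has degree $\delta$ and is onto on fundamental groups. By \cite{E}, a map of non-zero degree between closed oriented surfaces is homotopic to a pinch followed by a branched covering. Our map is not homotopic to an unbranched covering, so $g-1>\delta(h-1)$. If $\delta\ge3$, then $h\le(g+1)/3$ and $n\ge4(g-h)\ge(8g-4)/3$. If $\delta=2$, then $h\le g/2$. Moreover $m_i(2-m_i)\le1$, so \eqref{genus} gives $k\ge4g+4-8h$, and hence $n\ge8g+4-12h$.
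\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Since $(8g-4)/3\ge(12g-4)/5$ for $g\ge2$, the statement follows from Lemmas \ref{non-ruled} and \ref{ruled}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{examples}, only the lower bound is needed. For $h\le\lfloor g/2\rfloor$, the number $8g+4-12h$ is at least $2g+4$ for $g$ even and at least $2g+10$ for $g$ odd. We also have $(12g-4)/5\ge2g+4$ for $g\ge12$ and $(12g-4)/5\ge2g+10$ for $g\ge27$. So Theorem \ref{structure} covers all cases but $g=10,25$. For these, the numbers $3\lceil(4g-3)/5\rceil+1$ and $(8g-4)/3$ in Lemmas \ref{non-ruled} and \ref{ruled} are $25$ and $76/3$ when $g=10$, and $61$ and $196/3$ when $g=25$. They exceed $24$ and $60$, respectively.
\end{proof}

\section{Slope}

In this section we prove Theorem \ref{slope}. The examples come from the Cartwright-Steger surface $Y$, which is a ball quotient with $\chi(Y)=3$ and $\sigma(Y)=1$. Its Albanese map is a fibration of genus $19$ over an elliptic curve \cite{CKY}, and all fibers are stable curves \cite{KY}. After separating critical values, it is thus a Lefschetz fibration over $T^2$ with three critical points.

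\begin{proof}[Proof of Theorem \ref{slope}]
The inequality is Proposition \ref{signature}. Choose two simple loops in $T^2$ which meet once and avoid the critical values, and let $x,y$ be their monodromies. Let $Y_m\to T^2$ be the pullback of $Y$ by the covering associated with $m\Z\times m\Z$. It has $3m^2$ critical points and signature $m^2$. Let $Q$ be a one-holed torus which is a thin neighborhood of one closed lift of each loop. The part of $Y_m$ over $Q$ is a surface bundle whose Betti numbers are bounded independently of $m$. So by Novikov additivity, the part over the complementary disk has signature $m^2+O(1)$.

The boundary monodromy of the latter part is a commutator of $x^{\pm m}$ and $y^{\pm m}$. Every mapping class of a closed surface is a product of right-handed twists along non-separating curves. Fixing such expressions for $x^{\pm1}$ and $y^{\pm1}$, we can close up this part by a Lefschetz fibration over a disk with $O(m)$ critical points, and hence with signature $O(m)$. The resulting fibrations over $S^2$ have $n=3m^2+O(m)$ and $\sigma=m^2+O(m)$, so that $\sigma/n$ tends to $1/3$.
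\end{proof}

\section{Monopole computation}\label{computation}

It remains to prove Theorem \ref{no handles}. Let $(X,\omega)$ be as in its statement. Then $X$ is simply connected, and if $b_2^+=1$, then $\chi-3\sigma=4b_2^-\ge0$. So we assume $b_2^+\ge2$. We fix a metric $\g_0$ compatible with $\omega$ and a Morse function $f$ with no critical point of index one. We set
\[
w=e^{Tf/2}\quad\text{and}\quad\g=w^{-2}\g_0,
\]
where the constant $T$ is fixed by the following lemma, a scalar form of Witten's estimate \cite{W}.

\begin{lemma}\label{Witten}
Use the metric $\g_0$, and let $\kappa_1\le\dots\le\kappa_4$ be the eigenvalues of $\Hess f$. If $T$ is large, then every non-zero function $u\in W^{1,2}(X)$ satisfies
\[
\int_X\left(|du|^2+(T\kappa_1-|\Ric|)u^2\right)e^{-Tf}>0.
\]
\end{lemma}

\begin{proof}
Put $\psi=e^{-Tf/2}u$. For any vector field $Y$, integration by parts shows that the integral equals $\int(|d\psi+\frac T2\psi Y|^2+V\psi^2)$, where
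\[
V=\frac{T^2}{4}(|df|^2-|Y|^2)+T\left(\frac{\dv Y-\sum\kappa_i}{2}+\kappa_1\right)-|\Ric|.
\]
Near each critical point $q$, take normal coordinates diagonalizing the Hessian, and let $Y=\theta\sum|\kappa_i(q)|x_i\partial_i$ with $0<\theta<1$. Cut $Y$ off in small balls, so that $|Y|<|df|$ away from the critical points. As $\theta\to1$, the coefficient of $T$ at $q$ tends to $\kappa_1+\sum_{\kappa_i<0}|\kappa_i|$, which is positive since the index of $q$ is not one. Thus for $\theta$ near $1$ and $T$ large, $V>0$ everywhere.
\end{proof}

Hereafter, $C$ denotes a positive constant which may depend on the data fixed so far, but not on the bundle $E$, the pair $(A,\Phi)$ or the parameter $r$ introduced below. We use the metric $\g$ unless we say otherwise.

\subsection{Equations}

For $\ell\ge0$, let $E_\ell$ be the Hermitian bundle of rank two with $c_1(E_\ell)=c_1(X)$ and $c_2(E_\ell)=\chi-\ell$, so that $E_0\cong TX$. A \emph{pair} $(A,\Phi)$ on $E=E_\ell$ consists of a unitary connection $A$ and an $E$-valued $1$-form $\Phi$. We fix $p>4$, and take pairs of class $W^{1,p}$ and gauge transformations of class $W^{2,p}$. On $\mathfrak{u}(E)$ we use the inner product $(\xi,\xi')=-\tr\xi\xi'$. Define
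\[
D_A\Phi=(d_A^*\Phi,\sqrt2\,d_A^-\Phi),\qquad\mu(\Phi)=(\Phi\wedge\Phi^\dagger)^+,\qquad\tau\xi=\xi+(\tr\xi)1_E.
\]
Then $\mu(\Phi)$ is a self-dual form with values in $\mathfrak{u}(E)$, and $(\tau\xi,\xi)\ge|\xi|^2$. For a real self-dual form $\eta$, we consider the equations
\begin{equation}\label{equation}
D_A\Phi=0,\qquad F_A^++\tau\mu(\Phi)=i\eta\,1_E.
\end{equation}
By the index theorem, $(d_A^*,d_A^+)$ on $\mathfrak{u}(E)$-valued $1$-forms has index $8c_2(E)-2c_1^2-2(\chi+\sigma)$, and $D_A$ has real index $2c_1^2-4c_2(E)-2(\chi-\sigma)$. Hence the virtual dimension of the moduli space on $E_\ell$ is
\begin{equation}\label{dimension}
4(c_2(E_\ell)-\chi)=-4\ell.
\end{equation}

\begin{lemma}\label{energy}
If \eqref{equation} with $\eta=0$ has a solution on some $E_\ell$, then $3\sigma\le\chi$.
\end{lemma}

\begin{proof}
Consider the connection $\left(\begin{smallmatrix}A&\Phi\\ \Phi^\dagger&0\end{smallmatrix}\right)$ on $E\oplus\C$. The trace-free part of its curvature is $F_1+F_2$, where $F_1$ is the trace-free part of $\operatorname{diag}(F_A+\tau(\Phi\wedge\Phi^\dagger),0)$, and $F_2$ is off-diagonal with entries $d_A\Phi$ and $(d_A\Phi)^\dagger$. The form $F_1$ is skew-Hermitian and anti-self-dual, while $F_2$ is Hermitian and self-dual. So the Chern-Weil formula gives
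\[
\frac{8\pi^2}{3}(3c_2(E)-c_1(E)^2)=\int_X\tr(F_1+F_2)^2=\|F_1\|^2+\|F_2\|^2\ge0.
\]
Since $3c_2(E)-c_1(E)^2=\chi-3\sigma-3\ell$, the lemma follows.
\end{proof}

Clifford multiplication identifies $T^*X\otimes E$ with $S^+\otimes\Hom(S^-,E)$, and $D_A$ with the twisted Dirac operator. Its Weitzenb\"ock formula reads
\begin{equation}\label{Weitzenbock}
\|D_A\Phi\|^2=\|\nabla_A\Phi\|^2-2\int_X(F_A^+,\mu(\Phi))+\int_X\Ric(\Phi,\Phi).
\end{equation}
Unlike the quadratic map in the Seiberg-Witten equation, $\mu$ has non-trivial zeros.

\begin{lemma}\label{zeros}
If $\mu(\Phi)=0$ at a point, then $\Phi=v\otimes e$ there, for a real covector $v$ and a unit vector $e$ of $E$.
\end{lemma}

\begin{proof}
A decomposable real $2$-form vanishes if its self-dual part does. Let $\phi_1,\phi_2$ be the components of $\Phi$ in a unitary frame. The equation $(\phi_j\wedge\bar\phi_j)^+=0$ shows that $\phi_j$ is a complex multiple of a real covector. If both are non-zero, then $(\phi_1\wedge\bar\phi_2)^+=0$ shows that these covectors are proportional.
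\end{proof}

\subsection{A priori estimate}

Unbounded sequences of solutions of such equations are known to produce two-valued harmonic forms or spinors \cite{T3,HW}. We only need a weak version of this, which we prove directly and combine with Lemma \ref{Witten}.

\begin{proposition}\label{coercive}
There is no sequence of pairs $(A_j,\Phi_j)$, on possibly varying bundles, such that $\|\Phi_j\|=1$, $\|\nabla_{A_j}\Phi_j\|$ is bounded, $\|D_{A_j}\Phi_j\|\to0$ and $\|\mu(\Phi_j)\|\to0$, where all norms are $L^2$ norms.
\end{proposition}

\begin{proof}
Suppose that such a sequence exists.

\noindent(1) The limit.

Let $\Theta(\Phi)$ be the symmetric tensor $|\Phi|^{-1}\operatorname{Re}\langle\Phi(\cdot),\Phi(\cdot)\rangle$, with $\Theta(0)=0$. The map $\Theta$ is gauge invariant, Lipschitz, and smooth away from $0$, and $\tr\Theta(\Phi)=|\Phi|$. So $M_j=\Theta(\Phi_j)$ is bounded in $W^{1,2}$. Passing to a subsequence, we may assume that $M_j\to M$ weakly in $W^{1,2}$, in $L^2$ and almost everywhere, and that $\mu(\Phi_j)\to0$ almost everywhere. Put $\iota(v)=v\otimes v/|v|$ and $\iota(0)=0$. By Lemma \ref{zeros}, $M=\iota(\phi)$ for a measurable real $1$-form $\phi$ with $\|\phi\|=1$.

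The map $\iota$ embeds $(\R^4\setminus0)/\pm1$ in $\operatorname{Sym}^2\R^4$. So there is a unique $L^2$ tensor, denoted by $\nabla\phi$, which satisfies $\nabla M=d\iota_\phi(\nabla\phi)$ where $\phi\ne0$ and vanishes where $\phi=0$. We define $d\phi$ and $d^*\phi$ from $\nabla\phi$ by the usual algebraic formulae. Note that $|\phi|=\tr M$ belongs to $W^{1,2}$, and that $\phi\otimes\phi=(\tr M)M$ belongs to $W^{1,1}$ and obeys the product rule.

\noindent(2) The equations $d^*\phi=0$ and $d^-\phi=0$.

Write $D_A=\mathsf{s}\circ\nabla_A$, where $\mathsf{s}$ is a real bundle map. Let $\zeta$ be a continuous function with compact support in $(0,\infty)$. Choose linear maps $\Lambda(M')$, depending continuously on the symmetric tensor $M'$ and compactly supported away from $M'=0$, such that
\[
\Lambda(\iota(v))\,d\iota_v(\xi)=\zeta(|v|)\,v\otimes\mathsf{s}(\xi)\qquad(\xi\in T^*X\otimes T^*X).
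\]
This is consistent since both sides are odd in $v$. Let $\epsilon(\Phi)$ be the norm of the restriction of $\Lambda(\Theta(\Phi))\,d\Theta_\Phi$ to the kernel of $\mathsf{s}$. It is a bounded, continuous and gauge invariant function. Since $d\Theta_{v\otimes e}(\xi)=d\iota_v(\operatorname{Re}\langle\xi,e\rangle)$, it vanishes on $\mu^{-1}(0)$. Then $\epsilon(\Phi_j)\to0$ in $L^2$, and
\[
|\Lambda(M_j)\nabla M_j|\le\epsilon(\Phi_j)|\nabla_{A_j}\Phi_j|+C_\zeta|D_{A_j}\Phi_j|\to0\quad\text{in }L^1.
\]
On the other hand, $\Lambda(M_j)\to\Lambda(M)$ in $L^2$ and $\nabla M_j\to\nabla M$ weakly. Hence $\Lambda(M)\nabla M=0$. As $\zeta$ is arbitrary, we get $\mathsf{s}(\nabla\phi)=0$.

\noindent(3) Integration by parts.

We claim that the components of $\phi$ in a local orthonormal frame satisfy
\begin{equation}\label{Jacobian}
d(\phi_a\,d\phi_b)=d\phi_a\wedge d\phi_b
\end{equation}
as distributions. Take smooth functions $0\le\zeta_\varepsilon\le1$ with compact support in $(0,\infty)$, equal to $1$ on $[\varepsilon,1/\varepsilon]$, such that $|\zeta_\varepsilon'(t)|\le C/t$. The $1$-form $\zeta_\varepsilon(|v|)v_a\,dv_b$ is even, so it is the pullback by $\iota$ of a compactly supported smooth $1$-form $\gamma$ on $\operatorname{Sym}^2\R^4$. Approximating $M$ in $W^{1,2}$ by smooth maps gives $d(M^*\gamma)=M^*d\gamma$. The term involving $\zeta'_\varepsilon$ is bounded by $C\sum|d\phi_c|^2$ and is supported where $0<|\phi|<\varepsilon$ or $|\phi|>1/\varepsilon$. So it tends to zero in $L^1$, and \eqref{Jacobian} follows. Thus the expressions $\nabla_a\phi_b\nabla_c\phi_d-\nabla_c\phi_b\nabla_a\phi_d$, multiplied by smooth coefficients, can be integrated by parts as if $\phi$ were smooth. In particular $\int d\phi\wedge d\phi=0$, and so $d\phi=0$ by (2).

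\noindent(4) The contradiction.

We now use the metric $\g_0$, and put $\rho=e^{-Tf}$. The equation $d^*\phi=0$ for $\g$ becomes $\dv(\rho\phi)=0$, that is, $\dv\phi=T\phi(\nabla f)$. By (3), with summation over repeated indices,
\begin{multline*}
\int\rho\left(\nabla_a\phi_b\nabla_b\phi_a-(\dv\phi)^2\right)\\
=\int\rho\left(-\Ric(\phi,\phi)+T\,\nabla_af\,\phi_b\nabla_b\phi_a-T\phi(\nabla f)\dv\phi\right).
\end{multline*}
Integrating the divergence of $\rho\,\phi(\nabla f)\phi$ gives $\int\rho\,\nabla_af\,\phi_b\nabla_b\phi_a=-\int\rho\Hess f(\phi,\phi)$. Since $\nabla\phi$ is symmetric, we obtain
\[
\int\rho\left(|\nabla\phi|^2+(\Ric+T\Hess f)(\phi,\phi)\right)=0.
\]
As $|d|\phi||\le|\nabla\phi|$, this contradicts Lemma \ref{Witten} for $u=|\phi|$.
\end{proof}

\begin{corollary}\label{bound}
For each $L$ there is a constant $C_L$ such that $|\Phi|\le C_L$ for every pair satisfying $|D_A\Phi|\le1$ and $|F_A^++\tau\mu(\Phi)|\le L$ pointwise.
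\end{corollary}

\begin{proof}
In this proof $C$ may depend on $L$. We have
\[
-2(F_A^+,\mu(\Phi))\ge2|\mu(\Phi)|^2-C|\Phi|^2.
\]
So \eqref{Weitzenbock} gives $\|\nabla_A\Phi\|^2+\|\mu(\Phi)\|^2\le C(1+\|\Phi\|^2)$. If $\|\Phi\|$ were unbounded, then the forms $\Phi/\|\Phi\|$ would contradict Proposition \ref{coercive}. Hence $\|\Phi\|\le C$. Next, we apply \eqref{Weitzenbock} to $u\Phi$, where $u=|\Phi|^q$ and $q\ge0$. We have
\begin{align*}
|\nabla_A(u\Phi)|^2&\ge|du|^2|\Phi|^2+(2q+1)u^2\bigl|d|\Phi|\bigr|^2,\\
|D_A(u\Phi)|^2&\le|du|^2|\Phi|^2+2qu^2\bigl|d|\Phi|\bigr|+u^2.
\end{align*}
It follows that $\|d|\Phi|^{q+1}\|^2\le C(q+1)^2\int(1+|\Phi|^{2q+2})$. Moser iteration with $q+1=1,2,4,\dots$ gives the pointwise bound.
\end{proof}

\subsection{Large perturbation}

In this subsection we use the metric $\g_0$. The canonical $\mathrm{spin}^c$ structure has $S^+=\Lambda^{0,0}\oplus\Lambda^{0,2}$ and $S^-=\Lambda^{0,1}\cong E_0$. Give its determinant line the connection for which the Dirac operator is $\sqrt2(\bar\partial+\bar\partial^*)$, and let $B$ be the corresponding $\mathrm{spin}^c$ connection on $S^-$ for the metric $\g$. Then $A$ and $B$ induce a connection on $H=\Hom(S^-,E)$. We identify $T^*X\otimes E$ isometrically with $S^+\otimes H$, and write
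\[
\Psi=w^{-1/2}\Phi=(\alpha,\beta)\in\Omega^0(H)\oplus\Omega^{0,2}(H).
\]
By the conformal covariance of Dirac operators, $D_A\Phi=0$ is equivalent to $\mathcal{D}\Psi=0$, where $\mathcal{D}=\sqrt2(\bar\partial_H+\bar\partial_H^*)$.

Let $\nabla$ be the direct sum connection on $H\oplus(\Lambda^{0,2}\otimes H)$, and let $c$ denote Clifford multiplication. As in \cite{T1}, we expand $\|\mathcal{D}\Psi\|^2$ using the K\"ahler identities and the fact that $\bar\partial_H^2\alpha-F_H^{0,2}\alpha$ is a contraction of the Nijenhuis tensor with $\nabla\alpha$. The result is
\begin{equation}\label{Kahler}
\|\mathcal{D}\Psi\|^2=\|\nabla\Psi\|^2+\int\langle c(F_H^+)\Psi,\Psi\rangle+\int O(|\beta|^2+|\beta||\nabla\Psi|).
\end{equation}
Here
\[
\langle c(F_H^+)\Psi,\Psi\rangle=-2(F_A^+,\mu(\Psi))-b(\Psi),
\]
where $b(\Psi)=\langle c(F_B^+)\Psi,\Psi\rangle$ and $F_B$ acts on $H$ by composition on the right.

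The component of $\mu(\Psi)$ along $\omega$ is $-\frac i2(\alpha\alpha^\dagger-\beta\beta^\dagger)\omega$, and the norm of the remaining component is a constant multiple of $|\beta\alpha^\dagger|$. Put
\[
\mu_0=-\tfrac i2\omega\,1_E\quad\text{and}\quad\mathcal{O}=\{(\alpha,0)\mid\alpha\text{ is unitary}\}.
\]
If $\mu(\Psi)$ is close to $\mu_0$, then $\alpha\alpha^\dagger\ge1/2$, and so $|\beta|\le C|\beta\alpha^\dagger|$. Hence there is $\varepsilon>0$ such that
\begin{equation}\label{vacuum}
|\mu(\Psi)-\mu_0|\le\varepsilon\quad\Longrightarrow\quad\dist(\Psi,\mathcal{O})\le C|\mu(\Psi)-\mu_0|\ \text{ and }\ |\Psi|^2\le3.
\end{equation}
Using the polar decomposition of $\alpha$ and a cutoff function, choose a smooth, fiber preserving and gauge equivariant map $P\colon S^+\otimes H\to\Lambda^+\otimes\mathfrak{u}(E)$ with $P(\alpha,0)=\alpha F_B^+\alpha^{-1}$ on $\mathcal{O}$, which has compact support in the set where $\alpha$ is invertible. For $r\ge1$, we consider the equations
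\begin{equation}\label{large}
\mathcal{D}\Psi=0,\qquad F_A^++w\tau(\mu(\Psi)-r\mu_0)-P(\Psi/\sqrt r)=0.
\end{equation}
Apart from the term $P$, they are \eqref{equation} for $\eta=-\frac32rw\omega$.

\begin{proposition}\label{unique}
If $r$ is large, then \eqref{large} has no solution on $E_\ell$ for $\ell>0$. On $E_0$ it has exactly one solution up to gauge, and this solution is regular.
\end{proposition}

\begin{proof}
For any pair, put $\nu=\mu(\Psi)-r\mu_0$, and let $Z$ be the left hand side of the second equation in \eqref{large}. Then
\[
-2(F_A^+,\mu(\Psi))=2w(\tau\nu,\nu)-2(P(\Psi/\sqrt r),\nu)-2(Z,\nu)-2r(F_A,\mu_0).
\]
Since $d\omega=0$ and $c_1(E)=c_1(S^-)$, we have $\int(F_A,\mu_0)=\int(F_B,\mu_0)$, where $\mu_0$ also denotes $-\frac i2\omega1_{S^-}$. So \eqref{Kahler} gives
\begin{equation}\label{estimate}
\|\nabla\Psi\|^2+\|\nu\|^2\le C\left(\|\mathcal{D}\Psi\|^2+\|Z\|^2+\int r\,\mathcal{E}(\Psi/\sqrt r)\right),
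\end{equation}
where
\[
\mathcal{E}(\Psi)=|2(P(\Psi),\mu(\Psi)-\mu_0)+2(F_B,\mu_0)+b(\Psi)|+|\beta|^2.
\]
We claim that
\begin{equation}\label{error}
\mathcal{E}(\Psi)\le C\dist(\Psi,\mathcal{O})^2.
\end{equation}
Since $\mathcal{E}(\Psi)\le C(1+|\Psi|^2)$, it suffices to check this near a point $(\alpha_0,0)$ of $\mathcal{O}$. Identify the fibers of $E$ and $S^-$ by $\alpha_0$. Up to terms of second order, the expression inside the absolute value is
\[
2(F_B^+,\mu(\Psi))+b(\Psi)=-\langle c([F_B^+,\cdot\,])\Psi,\Psi\rangle.
\]
The self-adjoint operator $c([F_B^+,\cdot\,])$ annihilates $(1,0)$, so this vanishes to second order, and \eqref{error} follows.

Now consider solutions of \eqref{large}. By \eqref{estimate}, $\|\nabla\Psi\|^2+\|\nu\|^2\le C(r+\|\Psi\|^2)$, and hence $\|\mu(\Psi)\|\le C(r+\|\Psi\|)$. If $\|\Psi\|^2/r$ were unbounded, then the forms $\Phi/\|\Phi\|$ would contradict Proposition \ref{coercive}. Thus $\|\nu\|^2\le Cr$, and the set $\Omega=\{|\nu|>\varepsilon r\}$ has volume at most $C/r$. By \eqref{vacuum}, the function $u=\max\{|\Psi|-\sqrt{3r},0\}$ vanishes outside $\Omega$. By the H\"older, Sobolev and Kato inequalities,
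\[
\|u\|^2\le Cr^{-1/2}(\|\nabla\Psi\|^2+\|u\|^2).
\]
Outside $\Omega$, we have $r\mathcal{E}(\Psi/\sqrt r)\le C|\nu|^2/r$ by \eqref{vacuum} and \eqref{error}. On $\Omega$, we have
\[
r\mathcal{E}(\Psi/\sqrt r)\le C(r+|\Psi|^2)\le C(|\nu|^2/r+u^2).
\]
So for large $r$, \eqref{estimate} yields $\|\nabla\Psi\|^2+\|\nu\|^2\le Cr^{-1/2}(\|\nabla\Psi\|^2+\|\nu\|^2)$, and then $\nabla\Psi=0$ and $\nu=0$. This means that $\beta=0$ and that $\alpha/\sqrt r$ is a unitary isomorphism from $(S^-,B)$ to $(E,A)$. Hence $\ell=0$, and the pair is gauge equivalent to $A=B$, $\Psi=\Psi_0=(\sqrt r,0)$, which is indeed a solution.

Finally, let $(a,\psi)$ solve the linearized equations at $(B,\Psi_0)$. Applying \eqref{estimate}, \eqref{vacuum} and \eqref{error} to $(B+ta,\Psi_0+t\psi)$, we get $\|\nabla\Psi\|^2+\|\nu\|^2=O(t^4)$. So $\nu$ and $\nabla\Psi$ have zero derivative at $t=0$. The first condition gives $\psi=\xi\Psi_0$ for a section $\xi$ of $\mathfrak{u}(E)$, and then the second gives $a=-d_B\xi$. Thus $(a,\psi)$ is tangent to the gauge orbit. The stabilizer is trivial and the index is zero by \eqref{dimension}, so the linearization is onto.
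\end{proof}

\subsection{Cobordism}

We call a pair \emph{reducible} if $\Phi=0$ or $\Phi$ takes values in a parallel line subbundle $L\subset E$. Irreducible pairs have trivial stabilizer, and $P$ vanishes on reducible pairs. For a reducible solution of \eqref{equation}, we have
\[
\tr F_A^+=2i\eta\quad\text{or}\quad(2F_{L^\perp}-F_L)^+=i\eta.
\]
In either case the harmonic part of $\eta$ lies in a fixed countable set $\mathcal{W}$, the projection of $\pi H^2(X;\Z)$ to the space of self-dual harmonic forms. The harmonic part of $w\omega$ is non-zero, since it pairs positively with $\omega$. So we can fix $r$ as in Proposition \ref{unique} such that the harmonic part of $\eta_1=-\frac32rw\omega$ is not in $\mathcal{W}$. As $b_2^+\ge2$, there is a smooth path $\eta_t$ from $\eta_0=0$ to $\eta_1$ whose harmonic part avoids $\mathcal{W}$ for $t>0$. We consider the family
\begin{equation}\label{family}
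\left(D_A\Phi,\ F_A^++\tau\mu(\Phi)-i\eta_t1_E-tP(\Psi/\sqrt r)\right)=\mathfrak{q}(A,\Phi)\qquad(0\le t\le1),
\end{equation}
where $\mathfrak{q}$ is a perturbation of the following kind.

Let $G_A=(1+\nabla_A^*\nabla_A)^{-1}$, acting on sections of $E$. By the maximum principle, $\sup|G_Au|\le\sup|u|$. Given a smooth vector field $Y$ and smooth functions $f_1,\dots,f_m$ with $m\ge0$, we associate to each pair the section
\begin{equation}\label{section}
s=G_Af_mG_A\cdots f_1G_A(\Phi(Y)),
\end{equation}
and we put $\hat s=s/\sqrt{1+|s|^2}$. A \emph{perturbation} is a finite sum of terms $\theta\otimes\hat s$ in the first component and of skew-Hermitian parts of terms $\theta\otimes\hat s_1\hat s_2^\dagger$ in the second. The coefficients $\theta$ are smooth complex sections of $\Lambda^0\oplus\Lambda^-$ and of $\Lambda^+$, respectively. The \emph{size} of a perturbation is the sum of the supremum norms of its coefficients. It bounds $|\mathfrak{q}|$ pointwise, and we always take it to be at most $1$. A perturbation is defined on all the bundles $E_\ell$ at once. It is smooth and gauge equivariant, and its derivative is compact as a map to $L^p$.

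\begin{lemma}\label{span}
At an irreducible pair, the values of the perturbations span a dense subspace of the $L^p$ sections of $((\Lambda^0\oplus\Lambda^-)\otimes E)\oplus(\Lambda^+\otimes\mathfrak{u}(E))$.
\end{lemma}

\begin{proof}
It suffices to show that the sections \eqref{section} span almost every fiber of $E$. Let $\Pi$ be the orthogonal projection of $L^2(E)$ onto the closure of the module which they generate over the smooth complex functions. It commutes with multiplication by functions, so it is a measurable bundle endomorphism. It also commutes with $G_A$. Therefore $\Pi\Phi=\Phi$, the space $W^{1,2}$ is preserved by $\Pi$, and $\int\langle\nabla_Au,\nabla_Av\rangle=0$ whenever $u,v\in W^{1,2}$ satisfy $\Pi u=u$ and $\Pi v=0$. Apply this to $(f_1u,v)$ and $(u,f_1v)$ for a real function $f_1$, and subtract. Since $\langle u,v\rangle=0$ pointwise, we get $\int\langle\nabla_Au,df_1\otimes v\rangle=0$. Thus $\nabla_A$ preserves the image and the kernel of $\Pi$, that is, $\Pi$ is parallel. By irreducibility, $\Pi=1$.
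\end{proof}

\begin{lemma}\label{compact}
The integers $\ell$ for which \eqref{family} has a solution on $E_\ell$ are bounded independently of $\mathfrak{q}$. Let $(t_j,A_j,\Phi_j)$ be solutions on $E_\ell$ for perturbations $\mathfrak{q}_j$, where $t_j\to t$ and the size of $\mathfrak{q}_j-\mathfrak{q}$ tends to zero. Then either a subsequence converges in $W^{1,p}$ up to gauge, or there is a solution for $t$ and $\mathfrak{q}$ on some $E_{\ell'}$ with $\ell'>\ell$. If all $(A_j,\Phi_j)$ are reducible, then so is the solution obtained in either case.
\end{lemma}

\begin{proof}
By Corollary \ref{bound}, $\Phi$ and $F_A^+$ are uniformly bounded. So the formula $\|F_A^-\|^2-\|F_A^+\|^2=4\pi^2(2c_2(E)-c_1^2)$ bounds $\ell$ and $\|F_A\|$. By Uhlenbeck's theorem \cite{U1} (see also \cite[Section 4.4]{DK}), a subsequence converges up to gauge, weakly in $W^{1,p}_{\mathrm{loc}}$, outside the finite set $S$ of points where $|F_{A_j}|^2$ concentrates. The limit $(A,\Phi)$ has $F_A$ and $\nabla_A\Phi$ in $L^2$, while $F_A^+$, $\Phi$ and $D_A\Phi$ are bounded. By \cite[Theorem 2.1]{U2}, a connection with $L^2$ curvature on a punctured four-ball is gauge equivalent near the puncture to a $W^{1,2}$ connection, which we may put in Coulomb gauge. Elliptic regularity then extends $(A,\Phi)$ to a $W^{1,p}$ pair on a bundle $E'$ over $X$ with $c_1(E')=c_1(X)$.

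Suppose that sections $u_j$ are uniformly bounded and converge to $u$ in $L^2_{\mathrm{loc}}(X\setminus S)$. Then $G_{A_j}u_j$ is uniformly bounded and has bounded energy. Any limit $v$ of a subsequence satisfies $(1+\nabla_A^*\nabla_A)v=u$ outside $S$, and hence on $X$, because points have zero capacity. So $G_{A_j}u_j\to G_Au$. It follows that the perturbation terms converge in $L^p$. Thus $(t,A,\Phi)$ solves \eqref{family}, and by ellipticity the convergence is strong on compact subsets of $X\setminus S$. Since $F_{A_j}^+$ does not concentrate, $8\pi^2(c_2(E_\ell)-c_2(E'))$ is the energy concentrated at $S$, and this gives the alternative. The last assertion holds because parallel projections converge to a parallel projection, which extends over $S$.
\end{proof}

We can now complete the proof.

\begin{proof}[Proof of Theorem \ref{no handles}]
Suppose that $3\sigma>\chi$. Let $\mathcal{M}_\ell(\mathfrak{q})$ be the space of gauge equivalence classes of solutions $(t,A,\Phi)$ of \eqref{family} on $E_\ell$. For $\mathfrak{q}=0$, Lemma \ref{energy}, the choice of $\eta_t$ and Proposition \ref{unique} show that, over all $\ell\ge0$:
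\begin{enumerate}
\item there is no solution with $t=0$;
\item there is no reducible solution;
\item there is exactly one solution with $t=1$, which lies on $E_0$ and is regular.
\end{enumerate}
By Lemma \ref{compact} and the implicit function theorem, these statements hold for all $\mathfrak{q}$ of sufficiently small size. We only use such perturbations.

We argue by downward induction on $\ell$. Suppose that $\mathcal{M}_{\ell'}(\mathfrak{q})$ is empty for all $\ell'>\ell$, as is the case for large $\ell$. By Lemma \ref{compact}, this persists under small changes of $\mathfrak{q}$, the space $\mathcal{M}_\ell(\mathfrak{q})$ is compact, and $\mathcal{M}_\ell(\mathfrak{q}')$ lies in any given neighborhood of it when $\mathfrak{q}'$ is close to $\mathfrak{q}$. By (2) and Lemma \ref{span}, finitely many perturbations span the cokernels of the linearization at all points of such a neighborhood. So by Sard's theorem, an arbitrarily small change of $\mathfrak{q}$ makes $\mathcal{M}_\ell(\mathfrak{q})$ regular. By \eqref{dimension} its dimension is $1-4\ell$, and so it is empty if $\ell>0$.

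We thus arrive at a perturbation for which $\mathcal{M}_0(\mathfrak{q})$ is a compact one-manifold. By (1) and (3), it has exactly one boundary point, which is impossible. Therefore $3\sigma\le\chi$.
\end{proof}

\end{document}
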